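\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\A{{\mathcal A}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\Re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{co}[theorem]{Corollary}

\begin{document}

\title[Busemann's theorem in higher codimension]{Busemann's theorem in higher codimension: the complex and the real case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the complex Busemann theorem of Koldobsky, Paouris and Zymonopoulou by proving that the volumes of two-dimensional complex sections of a complex convex body define a norm on bivectors, in any codimension. We then show that the corresponding statement for $k$-dimensional sections is false for all large $k$. The second proof also works over the reals, where it disproves Busemann's conjecture on the convexity of the Hausdorff area density.
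\end{abstract}
\maketitle

\section{Introduction}

Busemann \cite{Bu} proved that if $K$ is an origin symmetric convex body in $\R^n$, then $|\xi|_2/|K\cap\xi^\bot|$ is a norm. Here $|\cdot|$ denotes volume and $|\cdot|_2$ the Euclidean norm. Koldobsky, Paouris and Zymonopoulou \cite{KPZ} found the complex version. If $K$ is a {\it complex convex body}, that is, the unit ball of a norm on $\C^n$, and $H_\xi$ is the complex hyperplane orthogonal to $\xi$, then $|\xi|_2/|K\cap H_\xi|^{1/2}$ is a norm. Equivalently, the complex intersection body of $K$ is convex. For $L_p$-versions see \cite{EH}. In this paper we ask what remains of these theorems in higher codimension.

Let $\F$ be $\R$ or $\C$, put $\beta=\dim_\R\F$, and let $X$ be a normed space over $\F$. For a non-zero simple $k$-vector $\sigma=v_1\wedge\dots\wedge v_k$ set
$$A(\sigma)=\Big|\Big\{y\in\F^k:\ \Big\|\sum y_iv_i\Big\|\le1\Big\}\Big|^{-1/\beta},$$
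and let $A(0)=0$. Exterior powers are taken over $\F$, so $A(t\sigma)=|t|A(\sigma)$. If $X=\F^n$ has unit ball $K$ and $E_\sigma$ is the span of the $v_i$, then $A(\sigma)=|\sigma|_2/|K\cap E_\sigma|^{1/\beta}$. We call $A$ the {\it $k$-density} of $X$. When $\dim X<\infty$, we say that it is {\it convex} if it extends to a norm on $\Lambda^kX$. This happens exactly when
\begin{equation}\label{triangle}
A(\sigma)\le\sum A(\sigma_j)\quad\text{whenever }\sigma=\sum\sigma_j\text{ and all }\sigma,\sigma_j\text{ are simple}.
\end{equation}
The two theorems above say that the $k$-density is convex for $k=\dim X-1$.

For $\F=\R$ the function $A$ is, up to a constant, the density of the $k$-dimensional Hausdorff measure. Busemann conjectured that it is always convex; see \cite[Problem 10]{BP}, \cite[Problem 7.7.1]{Th} and the account in \cite{BI2}. Burago and Ivanov \cite{BI2} proved this for $k=2$, and Bernig \cite{Be} gave another proof. Vasilyev \cite{Va} showed that a stronger property, the existence of area non-increasing projections, can fail for $k=2$, and he expected Busemann's conjecture to fail as well. He also considered the real density of codimension two in complex spaces. To our knowledge, the real conjecture was open for every $k\ge3$, and the complex question for every $k\ge2$.

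In Section \ref{two} we prove that {\it the $2$-density of every complex normed space is convex}, in a form which contains the theorem of \cite{KPZ}. It is natural to hope that the same is true for all $k$. In Sections \ref{forms}--\ref{upper} we show that it is not: {\it for both fields and all sufficiently large $k$, the $k$-density need not be convex}, and (\ref{triangle}) can fail by a factor exponential in $k$. Section \ref{forms} derives from convexity a limiting family of multilinear forms on Gaussian space. Sections \ref{lower} and \ref{upper} give incompatible lower and upper estimates for the bilinear form of this family. We do not determine the least $k$ for which convexity fails.

Both arguments use calibrating forms built from supporting functionals, or defined on spaces with the supremum norm, as in \cite{BI2}.

\section{Two-dimensional sections of complex convex bodies}\label{two}

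\begin{theorem}\label{main2}
Let $K$ be a complex convex body in $\C^n$, and let $H$ be a complex subspace of dimension at most $n-2$. Then the function
$$\sigma\mapsto\frac{|\sigma|_2}{|K\cap(H\oplus E_\sigma)|^{1/2}},$$
defined on simple bivectors of $H^\bot$, extends to a norm on $\Lambda^2H^\bot$. In particular, the $2$-density of every finite-dimensional complex normed space is convex.
\end{theorem}

If $\dim H=n-3$, the Hodge star of $H^\bot$ turns this function into $|\xi|_2/|K\cap H_\xi|^{1/2}$, $\xi\in H^\bot$. Thus the theorem of \cite{KPZ} is the special case $\dim H^\bot=3$.

The proof rests on an inequality on the sphere $S^3\subset\C^2$. Integrals in this section, unless indicated otherwise, are taken against the uniform probability on $S^3$. Put
$$[a,b]=a_1b_2-a_2b_1,\qquad D=\bar z_1\frac{\partial}{\partial z_2}-\bar z_2\frac{\partial}{\partial z_1}.$$
The field $D$ is tangent to $S^3$, commutes with $SU(2)$, and satisfies $\int Du=0$. A function has {\it weight $m$} if $u(tz)=t^mu(z)$ for $|t|=1$. The operator $D/(p+1)$ maps the spherical harmonics of bidegree $(p+1,p)$ isometrically onto those of bidegree $(p,p+1)$; see \cite{Fo}. So $D$, acting from weight $1$ to weight $-1$, has an inverse which is compact in $L_2$ and preserves smoothness.

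Call a norm {\it regular} if its square is smooth away from the origin and has positive definite real Hessian there. For a norm $N$ on $\C^2$ let $N_*(b)=\max\{|[a,b]|:N(a)\le1\}$. If $N$ is regular, so is $N_*$.

\begin{pr}\label{dirac}
Let $N$ be a regular norm on $\C^2$, and let $w>0$ be a smooth function of weight $0$. For every smooth $\Psi:S^3\to\C^2$ of weight $1$,
$$\Big|\int[\Psi,D\Psi]\Big|\le\left(\frac{\int w^2}{\int N^{-4}}\right)^{1/2}\int\frac{N_*(D\Psi)^2}{w}.$$
\end{pr}

For the Euclidean norm this is a form of B\"ar's estimate \cite{Bar} for the Dirac operator on $S^2$. We combine a dual variational problem, of the kind introduced by Clarke \cite{Cl}, with a count of zeros, as in the Pl\"ucker formula of \cite{FLPP}.

\begin{proof}
Let $M$ be the supremum of $\Re\int[D^{-1}G,G]$ over $G\in L_2$ of weight $-1$ with $\int N_*(G)^2/w\le1$. Since $G$ may be multiplied by a unimodular constant, it suffices to show that $M^2\int N^{-4}\le\int w^2$. We have $M>0$ because $[z,Dz]=1$. By the compactness of $D^{-1}$ the supremum is attained, at some $G=D\Psi$.

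The form $\int[\Psi,D\Psi']$ is symmetric. Hence the Euler--Lagrange equation says that, almost everywhere, the functional $\Re[\Psi,\cdot\,]$ is $M/w$ times the differential of $N_*^2/2$ at $G$. Consequently
\begin{equation}\label{EL}
N_*(D\Psi)=\frac wMN(\Psi),\qquad |[\Psi,D\Psi]|\le\frac wMN(\Psi)^2,
\end{equation}
and $D\Psi=wJ(\Psi)/M$ for a Lipschitz map $J$.

Use the coordinate $\zeta=z_2/z_1$ on $\C P^1$ and write $\Psi=\psi(\zeta)/\bar z_1$. Then $D\Psi=\partial_\zeta\psi/(\bar z_1z_1^2)$, and the point $\zeta=\infty$ is treated by a rotation. Elliptic regularity gives successively $\psi\in W^{1,p}_{loc}$ for all $p<\infty$ and $\psi\in C^1$. Also, $|\partial_\zeta\psi|_2\le C|\psi|_2$ locally. By the Carleman similarity principle (see \cite{FHS}), a function with this property is locally the product of a continuous invertible complex matrix and an antiholomorphic vector function. Therefore $\Psi$ has finitely many zeros on $\C P^1$, and near each of them
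$$\psi=(\bar\zeta-\bar\zeta_0)^m\tilde\psi,\qquad m\ge1,$$
where $\tilde\psi$ is continuous and $\tilde\psi(\zeta_0)\ne0$.

Let $v=\Psi_2/\Psi_1$, defined where $\Psi_1\ne0$. Functions of weight $1$ are sections of a complex line bundle over $\C P^1$. Its Euler number is $1$, as the section $z_2$ shows. For almost every $a\in\C$, the section $\Psi_2-a\Psi_1$ has negative index at each zero of $\Psi$. By Sard's theorem, its other zeros are non-degenerate solutions $\zeta\in\C$ of $v=a$. The indices add up to $1$. So $v$ takes almost every value at some point where its Jacobian $|\partial_\zeta v|^2-|\partial_{\bar\zeta}v|^2$ is positive.

By (\ref{EL}),
$$|\partial_\zeta v|=|z_1|^2\frac{|[\Psi,D\Psi]|}{|\Psi_1|^2}\le\frac{w\,N(1,v)^2}{M(1+|\zeta|^2)}.$$
The area formula now gives
$$\pi\int N^{-4}=\int_\C\frac{da}{N(1,a)^4}\le\frac1{M^2}\int_\C\frac{w^2\,d\zeta}{(1+|\zeta|^2)^2}=\frac{\pi}{M^2}\int w^2.\qedhere$$
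\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
First let $H=\{0\}$. Inequality (\ref{triangle}) is preserved under limits of norms, so we may assume that the norm $\|\cdot\|$ with unit ball $K$ is regular. Fix independent vectors $e_1,e_2$. It is enough to find a $2$-form $\omega$ and $c>0$ such that $|\omega|\le cA$ on simple bivectors, with equality at $e_1\wedge e_2$.

Identify the span of $e_1,e_2$ with $\C^2$, and let $N_0$ be the restriction of the norm. For $z\in S^3$, let $f_z$ be the complex linear functional on $\C^n$ of norm one with $f_z(z)=\|z\|$. For $y\in\C^n$ the function $N_0(z)^{-3}f_z(y)$ has weight $-1$. Define
$$u_y=D^{-1}\big(N_0(z)^{-3}f_z(y)\big),\qquad \omega(y,y')=\int(u_yDu_{y'}-u_{y'}Du_y).$$
For independent $y,y'$, take $\Psi=(u_y,u_{y'})$ and $N(t)=\|t_1y'-t_2y\|$. Then $[t,D\Psi]=N_0^{-3}f_z(t_1y'-t_2y)$, so $N_*(D\Psi)\le N_0^{-3}$. Proposition \ref{dirac} with $w=N_0^{-2}$ yields
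\begin{equation}\label{cal2}
|\omega(y,y')|\le\Big(\int N_0^{-4}\Big)^{3/2}\Big(\int N^{-4}\Big)^{-1/2}.
\end{equation}
By the polar formula for volume, the right-hand side is $cA(y\wedge y')$.

To check equality, put $\Phi=z/N_0(z)^2$. Since $2DN_0=f_z(Dz)$, we have $f_z(D\Phi)=0$ and $[z,D\Phi]=N_0^{-2}$. It follows that $[y,D\Phi]=N_0^{-3}f_z(y)$ for $y\in\C^2$, that is, $u_y=[y,\Phi]$. Hence $\omega(e_1,e_2)=\int[\Phi,D\Phi]=\int N_0^{-4}$, which is equality in (\ref{cal2}).

For general $H$, let $p(x)=|K\cap(x+H)|$, $x\in H^\bot$. This function is log-concave and invariant under unimodular scalars. Ball \cite{Ba} proved that for an even log-concave function with finite positive integral,
$$x\mapsto\Big(4\int_0^\infty r^3p(rx)\,dr\Big)^{-1/4}$$
is a norm. Its unit ball $K'$ is here a complex convex body, and $|K'\cap E_\sigma|=\int_{E_\sigma}p=|K\cap(H\oplus E_\sigma)|$. Apply the first part to $K'$.
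\end{proof}

Together with \cite{KPZ}, the theorem settles all complex spaces of small dimension.

\begin{co}
In a complex normed space of dimension at most $4$, the $k$-density is convex for every $k$.
\end{co}

\section{Sections of high dimension and calibrating forms}\label{forms}

\begin{theorem}\label{maink}
Let $\F=\R$ or $\C$. There are $k_0$ and $c>0$ such that for every $k\ge k_0$ there exist a finite-dimensional normed space over $\F$ and simple $k$-vectors $\sigma\neq0$, $\sigma_1,\dots,\sigma_s$ in it with
$$\sigma=\sum_j\sigma_j,\qquad \sum_jA(\sigma_j)\le e^{-ck}A(\sigma).$$
\end{theorem}

Burago and Ivanov \cite{BI1} showed that a real density is convex if and only if flat discs minimize the corresponding area among Lipschitz chains with real coefficients and the same boundary. So we obtain the following.

\begin{co}
For every $k\ge k_0$ there are a finite-dimensional real normed space, a flat $k$-disc in it, and a Lipschitz chain with real coefficients which has the same boundary as the disc and smaller Hausdorff area.
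\end{co}

We make no claim about chains with integer coefficients.

The proof of Theorem \ref{maink} occupies the rest of the paper. Let $S_k=\{x\in\F^k:|x|_2^2=k\}$, and let $C(S_k)$ be the space of continuous $\F$-valued functions with the supremum norm. The coordinate functions $x_1,\dots,x_k$ span a Euclidean subspace of it. We shall derive a contradiction from the following assumption, which is in force from now on.

\smallskip
\noindent{\bf (H)} {\it For infinitely many $k$, inequality (\ref{triangle}) holds for all decompositions of $\sigma=x_1\wedge\dots\wedge x_k$ in $\Lambda^kC(S_k)$.}
\smallskip

All limits in $k$ are taken along a fixed free ultrafilter on this set of integers. The letter $C$ denotes absolute constants. For $g=(g_1,\dots,g_k)\in C(S_k)^k$ put
$$L_g=\Big\{y\in\F^k:\ \Big|\sum y_ig_i(x)\Big|\le k\text{ for all }x\in S_k\Big\}.$$
Thus $L_x$ is the Euclidean ball of radius $\sqrt k$. Apply the Hahn--Banach theorem to the seminorm $\inf\sum A(\sigma_j)$, the infimum being over decompositions into simple $k$-vectors. We get an alternating $k$-linear form $\omega=\omega_k$ on $C(S_k)$ with
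\begin{equation}\label{cal}
\omega(x_1,\dots,x_k)=1,\qquad|\omega(g)|\le(|L_x|/|L_g|)^{1/\beta}.
\end{equation}
This form is bounded. After averaging, we may assume that
\begin{equation}\label{inv}
\omega(g\circ U)=\det U\cdot\omega(g)
\end{equation}
for every linear isometry $U$ of $\F^k$. We refer to the $k$ arguments of $\omega$ as {\it slots}. For real continuous functions $B_i$ set
$$\Pi_k(B_1,\dots,B_k)=\Re\omega(B_1x_1,\dots,B_kx_k).$$
If all $|B_i|\le1$, the corresponding $L_g$ contains $L_x$. Hence
\begin{equation}\label{norm1}
|\Pi_k(B_1,\dots,B_k)|\le\prod\|B_i\|_\infty.
\end{equation}

Let $\A$ be the algebra of bounded real Lipschitz functions of finitely many of the variables $\rho_i=|x_i|$. Suppose that $h_1,\dots,h_r,\psi\in\A$ depend only on $\rho_1,\dots,\rho_m$, and call the slots with index greater than $m$ {\it free}. Put $h_1,\dots,h_r$ in distinct free slots of $\Pi_k$ and $1$ in all other slots. By (\ref{inv}) for permutations, the choice of slots is immaterial. Denote the limit in $k$ by $\la h_1,\dots,h_r\ra$. These are symmetric multilinear forms of norm at most one for the supremum norm, entries equal to $1$ may be deleted, and $\la1\ra=1$. Define also
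$$\la h_1,\dots,h_r\mid\psi\ra=\sum_{j\ge0}\frac{(-1)^j}{j!}\la h_1,\dots,h_r,\underbrace{\psi,\dots,\psi}_j\ra.$$
Adding $1$ to $\psi$ multiplies this by $e^{-1}$. Its derivative with respect to $\psi$ in a direction $h$ is $-\la h_1,\dots,h_r,h\mid\psi\ra$.

\begin{lemma}\label{limit}
The number $\la h_1,\dots,h_r\mid\psi\ra$ is the limit of $\Pi_k$ when $h_1,\dots,h_r$ are put in free slots, $1$ in a bounded number of slots, and $1-\psi/k$ in all the others.
\end{lemma}

\begin{proof}
If the ones occupy exactly the first $m$ slots, expand by the binomial formula. By (\ref{norm1}) we may pass to the limit term by term. Again by (\ref{norm1}), interchanging $1$ and $1-\psi/k$ in one slot changes the value by $O(1/k)$.
\end{proof}

For $h\in\A$, let $T_lh$ be the average of $h(\dots,tx_l,\dots)$ over $t$ in the unit disc of $\F$. With $\partial_l=\partial/\partial x_l$, the holomorphic derivative when $\F=\C$, we have $\partial_l(x_lT_lh)=h$. The next lemma allows us to trade a function for its primitive.

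\begin{lemma}\label{exchange}
Let $l\le m<b$. Let $h$ and $B_i$, $i\ne l,b$, be functions in $\A$ of $\rho_1,\dots,\rho_m$, and suppose that $B_i$ does not depend on $\rho_l$ when $i\le m$. Then $\Pi_k(B_1,\dots,B_k)$ takes the same value for $(B_l,B_b)=(1,h)$ and for $(B_l,B_b)=(T_lh,1)$.
\end{lemma}

\begin{proof}
By approximation we may assume that all functions are smooth. The field $Z=x_b\partial_l-\bar x_l\bar\partial_b$, with the bars omitted if $\F=\R$, is an $\F$-linear combination of infinitesimal isometries of trace zero. So (\ref{inv}) gives $\sum_i\omega(g_1,\dots,Zg_i,\dots,g_k)=0$.

Take $g_l=x_l$, $g_b=x_lT_lh$, and $g_i=B_ix_i$ otherwise. We have $Zg_b=x_bh$, so the real part of the term $i=b$ is the first value in the statement. We have $Zg_l=x_b$, so the real part of the term $i=l$ is minus the second value. For the remaining $i$, $Zg_i=x_ix_b\partial_lB_i$. This is zero if $i\le m$. If $i>m$, all $k$ entries of the term are unchanged by the transposition of $x_i$ and $x_b$. That map has determinant $-1$, so the term vanishes by (\ref{inv}).
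\end{proof}

We say that $h_1,\dots,h_j\in\A$ are {\it triangular} with respect to distinct indices $l_1,\dots,l_j$ if $h_i$ does not depend on $\rho_{l_{i'}}$ for any $i'>i$.

\begin{pr}\label{bounds}
Let $h_1,\dots,h_j$ be triangular with respect to $l_1,\dots,l_j$, and put $s_i=x_{l_i}T_{l_i}h_i$.

{\rm(a)} If the $s_i$ are bounded, then for any $h_{j+1},\dots,h_r\in\A$,
$$|\la h_1,\dots,h_r\ra|\le C^j\prod_{i\le j}\|s_i\|_\infty\prod_{i>j}\|h_i\|_\infty.$$

{\rm(b)} If $j\le2$, $h_0,\psi\in\A$, $|h_0|\le\psi$ and $|s_i|\le\delta_i\psi$, then
$$|\la h_0,h_1,\dots,h_j\mid\psi\ra|\le C\delta_1\cdots\delta_j.$$
\end{pr}

\begin{proof}
Let $I=\{l_1,\dots,l_j\}$, and take $m$ larger than the indices of all variables involved. Start with ones in the first $m$ slots, using Lemma \ref{limit} in case (b), and apply Lemma \ref{exchange} to $h_1,\dots,h_j$ in this order. Then slot $l_i$ of $\omega$ contains $s_i$. Write $y'$ for the part of $y\in\F^k$ with indices outside $I$. Note that the ratio of the volumes of the balls of radius $\sqrt k$ in $\F^k$ and in $\F^{k-j}$ tends to $(2\pi/\beta)^{\beta j/2}$.

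(a) Assume that all the norms on the right equal $1$. Then $L_g$ contains every $y$ with $|y_l|\le1$ for $l\in I$ and $|y'|_2\le(1-j/k)\sqrt k$. Now use (\ref{cal}).

(b) Assume that $\delta_i=1$. At a cost of $O(1/k)$, replace all remaining ones by $1-\psi/k$. One free slot $b$ of $\omega$ contains $h_0x_b$. We claim that this entry can be replaced by a function bounded by $3\psi$.

Write $x''=(x_{m+1},\dots,x_k)$ and $\chi(t)=t/\max(1,|t|)$. The average of the vector field $\chi(x_b)e_b$ under the isometries of $\F^{k-m}$, acting by $W\mapsto U^{-1}W\circ U$, is equivariant. It therefore equals $\kappa x''/(k-m)$, where
$$\kappa=\kappa(|x''|_2)=\frac{\E\big(|\xi_b|^2/\max(1,|\xi_b|)\big)}{\E|\xi_b|^2},\qquad\kappa(0)=1,$$
and $\xi$ is uniform on the sphere of radius $|x''|_2\le\sqrt k$. Since $\E|\xi_b|^4\le3(\E|\xi_b|^2)^2$, Jensen's inequality gives $\kappa\ge(1+\sqrt{3k/(k-m)})^{-1}\ge1/3$ for large $k$.

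For a vector field $W$ on $\F^{k-m}$, put $(1-\psi/k)x_i+\e h_0\kappa^{-1}W_i(x'')$ in each free slot $i$ of $\omega$, and differentiate at $\e=0$. By (\ref{inv}), the resulting linear functional of $W$ is invariant under the above action. So it has the same value at $\chi(x_b)e_b$ and at $\kappa x''/(k-m)$. By the symmetry of the free slots, this says that $h_0x_b$ may be replaced by $h_0\kappa^{-1}\chi(x_b)$. The claim follows.

Divide this entry by $3$ and add $b$ to $I$. Now $|I|\le3$, $|g_l|\le\psi$ for $l\in I$, and $g_i=(1-\psi/k)x_i$ otherwise. If $|y_l|\le1/3$ for $l\in I$ and $|y'|_2\le\sqrt k$, then for $k\ge\|\psi\|_\infty$,
$$\Big|\sum y_ig_i\Big|\le\psi+(1-\psi/k)k=k.$$
Hence $L_g$ contains all such $y$, and (\ref{cal}) completes the proof.
\end{proof}

It is essential that the constant in (b) does not depend on $\|\psi\|_\infty$.

\section{A lower estimate for the bilinear form}\label{lower}

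Let $\gamma$ be the Gaussian measure under which the $x_i\in\F$ are independent, with density proportional to $e^{-\beta|x_i|^2/2}$. We write $\|\cdot\|_\gamma$ and $(\cdot,\cdot)_\gamma$ for the norm and scalar product of $L_2(\gamma)$.

\begin{pr}\label{low}
For every $h\in\A$ we have $\la h,h\ra\ge0$ and
$$\|h\|_\gamma^4\le8\,\la h,h\ra\,\big(\|h\|_\gamma^2+\|\nabla h\|_\gamma^2\big).$$
\end{pr}

Functions in $\A$ are even. Denote by $h^{(j)}$ the component of degree $2j$ in the Hermite expansion of $h$.

\begin{lemma}\label{diag}
There is a bounded real sequence $\theta_0=1,\theta_1,\dots$ such that $\la h,\tilde h\ra=\sum_j\theta_j(h^{(j)},\tilde h^{(j)})_\gamma$ for all $h,\tilde h\in\A$.
\end{lemma}

\begin{proof}
For real continuous $h,\tilde h$ on $S_k$ put
$$b_k(h,\tilde h)=\frac1{k(k-1)}\,\partial_s\partial_t\big|_{s=t=0}\Re\omega\big((1+sh+t\tilde h)x\big).$$
This symmetric form is invariant under isometries, has norm at most $1$ by (\ref{norm1}), and converges to $\la h,\tilde h\ra$ on $\A$. By Grothendieck's theorem (see \cite{Pi}), there are probability measures $\mu,\tilde\mu$ with $|b_k(h,\tilde h)|\le C\|h\|_{L_2(\mu)}\|\tilde h\|_{L_2(\tilde\mu)}$. Averaging over the group, we may take both to be uniform.

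The spaces of spherical harmonics of degree $2j$ (of bidegree $(j,j)$ if $\F=\C$) are irreducible and pairwise inequivalent. So they are orthogonal for $b_k$, and on the $j$-th space $b_k$ is $\theta_{j,k}$ times the scalar product, with $|\theta_{j,k}|\le C$. Put $\theta_j=\lim_k\theta_{j,k}$.

Let $h$ be a polynomial in $\rho_1^2,\dots,\rho_m^2$. By invariance, its projection on the harmonics of degree at most $2j$ is its projection on the polynomials of degree at most $j$ in these $m$ variables. The moments of these variables on $S_k$ tend to the Gaussian moments. Thus $\lim b_k$ is given by the stated formula on polynomials. The general case follows from the uniform $L_2$-bound, the density of polynomials in $L_2(\gamma)$, and the convergence of the $L_2(S_k)$-norms to $\|\cdot\|_\gamma$ on continuous functions of polynomial growth.
\end{proof}

In particular, $\la h\ra=\int h\,d\gamma$, and the bilinear form extends continuously to the closure of $\A$ in $L_2(\gamma)$. Put $\alpha=\beta/2$.

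\begin{lemma}\label{rec}
For $j\ge1$ we have $4j(j+\alpha-1)\theta_{j-1}\ge(2j-1)^2\theta_j+\beta$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_1$ and $t=\alpha\rho^2$. Under $\gamma$, the variable $t$ has density proportional to $t^{\alpha-1}e^{-t}$. For $p\in C_c^\infty([0,\infty))$ put
$$q=2(tp''+\alpha p'),\qquad u=2tp'-p,\qquad V(\rho)=\rho^2/2+\e p(t).$$
For small $|\e|$ the function $V$ is convex and increasing. We have $T_1q=\beta p'$, so $\rho\,T_1(1+\e q)=V'(\rho)$. Also $\rho V'-V=\rho^2/2+\e u$.

Let $g_1=x_1T_1(1+\e q)$ and $g_i=(1-\e u/k)x_i$ for $i\ge2$. For $y=(y_1,y')$ we have, uniformly on $S_k$,
$$|y_1g_1|\le V(|y_1|)+\rho^2/2+\e u,$$
$$\Big|\sum_{i\ge2}y_ig_i\Big|\le\tfrac12|y'|_2^2+\tfrac12(k-\rho^2-2\e u)+O(1/k).$$
So $L_g$ contains the set $|y'|_2^2\le k-2V(|y_1|)-O(1/k)$. By Fatou's lemma, $\liminf|L_g|/|L_x|\ge\int e^{-\beta\e p}d\gamma$. Lemmas \ref{limit} and \ref{exchange}, together with (\ref{cal}), give
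$$\la1+\e q\mid\e u\ra\le\Big(\int e^{-\beta\e p}\,d\gamma\Big)^{-1/\beta}.$$
Both sides are $1+\e\int p\,d\gamma+O(\e^2)$. Comparing the terms of second order, we find
$$\la u-q,u-q\ra-\la q,q\ra\le(1+\beta)\Big(\int p\,d\gamma\Big)^2-\beta\|p\|_\gamma^2.$$

By a smooth cut-off this holds for polynomials $p$. Take the Laguerre polynomial $p=L_j=L_j^{(\alpha-1)}$, which has pure Hermite degree $2j$. The identities
$$tL_j''+(\alpha-t)L_j'=-jL_j,\qquad tL_j'=jL_j-(j+\alpha-1)L_{j-1}$$
give $q=-2(j+\alpha-1)L_{j-1}$ and $u-q=(2j-1)L_j$. It remains to use Lemma \ref{diag} and $(j+\alpha-1)\|L_{j-1}\|_\gamma^2=j\|L_j\|_\gamma^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
Put $\tilde\theta_j=\theta_j-\frac1{8(j+1)}$. Since $4(j+\alpha-1)-(2j-1)^2/(j+1)\le8$, Lemma \ref{rec} gives
$$\tilde\theta_{j-1}\ge a_j\tilde\theta_j,\qquad 0<a_j=\frac{(2j-1)^2}{4j(j+\alpha-1)}\le1-\frac1{2j}.$$
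The sequence $\tilde\theta_j$ is bounded, so $\tilde\theta_j\ge a_{j+1}\cdots a_J\tilde\theta_J\to0$ as $J\to\infty$. Thus $\theta_j\ge\frac1{8(j+1)}$. Finally, $\|\nabla h\|_\gamma^2=2\beta\sum j\|h^{(j)}\|_\gamma^2$, and the result follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{An upper estimate and the failure of convexity}\label{upper}

Proposition \ref{low} bounds $\la h,h\ra$ from below by a multiple of $\lambda^{-2}\|h\|_\gamma^2$ when $h$ oscillates with frequency about $\lambda$. We now construct random functions which violate this bound. We shall repeatedly use the estimate
\begin{equation}\label{osc}
|x_lT_l\cos(\lambda\rho_l+\varphi)|\le4/\lambda,
\end{equation}
valid for $\lambda>0$ and any phase $\varphi$ not depending on $\rho_l$. Its left-hand side is $\beta\rho_l^{1-\beta}|\int_0^{\rho_l}s^{\beta-1}\cos(\lambda s+\varphi)\,ds|$, so it follows by integration by parts.

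Let $\lambda>1$ be large, put $\eta=9/8$, and choose $n$ with $\eta^n\ge\lambda$. With independent phases $\varphi_i$, uniform in $[0,2\pi]$, set
$$c_i=\cos(\lambda\rho_i/i+\varphi_i)\quad(1\le i\le n),\qquad c_*=\cos(\lambda\rho_{n+1}+\varphi_{n+1}).$$
Consider the Riesz products
$$P_j=\prod_{i\le j}(1+c_i/2),\qquad R=\eta^{-n/2}c_*P_n.$$
At almost every point,
\begin{equation}\label{R}
\E R^2=\frac12,\qquad\E|\nabla R|_2^2=\frac{\lambda^2}2\Big(1+\frac19\sum_{i\le n}i^{-2}\Big)\le\lambda^2.
\end{equation}

Let $Q$ be a real trigonometric polynomial in the angles of these cosines, with Fourier coefficients $\hat Q(\xi)$. Let $\ell_\xi$ be the linear function of the $\rho_i$ corresponding to the frequency $\xi$. Averaging over the phases gives
\begin{equation}\label{kernel}
\E\,Q\otimes Q=\sum_\xi|\hat Q(\xi)|^2(\cos\ell_\xi\otimes\cos\ell_\xi+\sin\ell_\xi\otimes\sin\ell_\xi),
\end{equation}
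and $\sum|\hat Q(\xi)|^2=\E Q^2$.

\begin{lemma}\label{riesz}
If $h,\psi\in\A$ do not depend on $\rho_1,\dots,\rho_{n+1}$ and $|h|\le\psi$, then
$$|\E\la hR,hR\mid\psi\ra|\le C\lambda^{-2}.$$
\end{lemma}

\begin{proof}
Put $\Delta_j=\E\la hc_*P_n,hc_*P_n\mid\psi P_j\ra$. We have to estimate $\eta^{-n}\Delta_0$. Proposition \ref{bounds}(b) with the single index $n+1$, and (\ref{osc}), give $|\Delta_n|\le C/\lambda$.

For $1\le j\le n$ let $\psi_s=\psi P_{j-1}(1+sc_j/2)$ and $h_1=\psi P_{j-1}c_j/2$. Then
$$\Delta_{j-1}-\Delta_j=\int_0^1\E\la hc_*P_n,h_1,hc_*P_n\mid\psi_s\ra\,ds.$$
The phases $\varphi_{j+1},\dots,\varphi_n$ occur only in the two copies of $Q=P_n/P_j$. Average over them by (\ref{kernel}). We obtain a combination, of total weight $2\eta^{n-j}$, of terms $\la h_2,h_1,h_2\mid\psi_s\ra$, where $h_2$ is $hc_*P_j\cos\ell_\xi$ or $hc_*P_j\sin\ell_\xi$.

The pair $h_1,h_2$ is triangular with respect to $j,n+1$, and by (\ref{osc})
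$$|h_2|\le3\psi_s,\qquad|x_jT_jh_1|\le\frac{4j}\lambda\psi_s,\qquad|x_{n+1}T_{n+1}h_2|\le\frac{12}\lambda\psi_s.$$
Proposition \ref{bounds}(b) gives $|\Delta_{j-1}-\Delta_j|\le Cj\eta^{n-j}\lambda^{-2}$. Hence
$$\eta^{-n}|\Delta_0|\le C\eta^{-n}\lambda^{-1}+C\lambda^{-2}\sum_jj\eta^{-j}\le C\lambda^{-2}.\qedhere$$
\end{proof}

We want to remove the weight $\psi$ from this estimate. We choose $h$ so that this can be done by quadratic extrapolation.

Fix a positive integer $d$. Let $\mathcal J$ be a set of $M\ge\lambda^{\log\lambda}$ indices greater than $n+1$. Take standard real Gaussian variables $g_{al},g'_{al}$, independent of each other and of the phases, and put
$$\Gamma_a=\frac1{\sqrt M}\sum_{l\in\mathcal J}(g_{al}\cos\lambda\rho_l+g'_{al}\sin\lambda\rho_l),\qquad f=\prod_{a=1}^d(1+\sin\Gamma_a).$$
At a fixed point the $\Gamma_a$ are independent standard Gaussians. Their gradients are centered, independent of each other and of the $\Gamma_a$, and $\E|\nabla\Gamma_a|_2^2=\lambda^2$. With the absolute constant $\nu=1+\E\sin^2\Gamma_1>1$ we get
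\begin{equation}\label{f}
0\le f\le2^d,\qquad\E f=1,\qquad\E f^2=\nu^d,\qquad\E|\nabla f|_2^2\le d\nu^d\lambda^2.
\end{equation}
Define
$$m_j=\E\la fR,fR,\underbrace{f-1,\dots,f-1}_j\ra.$$

\begin{lemma}\label{graphs}
For fixed $d$ we have $\sum_{j\ge3}|m_j|/j!=o(\lambda^{-2})$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
Put $r=j+2$. Formula (\ref{kernel}) writes $\E\,R\otimes R$ as a convex combination of tensor squares of functions bounded by $1$. So $|m_j|\le2^{dr}$. We claim that for $\lambda\ge C$ also
\begin{equation}\label{mj}
|m_j|\le e^{5dr^2}\big((C/\lambda)^{r/2}+1/M\big).
\end{equation}

We compute in the $r$-fold projective tensor power of the complexified uniform closure of $\A$. This is a commutative Banach algebra, on which the $r$-linear form $\la\cdots\ra$ is a continuous functional. For $i<i'$, let $K_{ii'}$ be the element which is
$$\frac1M\sum_{l\in\mathcal J}(\cos\lambda\rho_l\otimes\cos\lambda\rho_l+\sin\lambda\rho_l\otimes\sin\lambda\rho_l)$$
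in the factors $i,i'$ and $1$ in the others. The $i$-th factor of $f\otimes f\otimes(f-1)^{\otimes j}$ is a trigonometric polynomial in $(\Gamma_1,\dots,\Gamma_d)$. Its coefficients $a_i(z)$, $z\in\{-1,0,1\}^d$, satisfy $\sum_z|a_i(z)|\le2^d$. The formula for the Gaussian characteristic function holds in any commutative Banach algebra, by power series. It gives
$$\E\,f\otimes f\otimes(f-1)^{\otimes j}=\sum_{z_1,\dots,z_r}\ \prod_ia_i(z_i)e^{-|z_i|_2^2/2}\ \exp\Big(-\sum_{i<i'}(z_i,z_{i'})K_{ii'}\Big).$$

Expand the right-hand side as $\sum_Gw_G\prod_{\{i,i'\}\in G}K_{ii'}$. Here $G$ runs over the multigraphs without loops on $\{1,\dots,r\}$. If $|G|$ is the number of edges, then
\begin{equation}\label{weights}
\sum_G|w_G|\,8^{|G|}\le2^{dr}e^{4dr^2}\le e^{5dr^2}.
\end{equation}
If a vertex $i\ge3$ is isolated, then $w_G$ contains the factor $\sum_za_i(z)e^{-|z|_2^2/2}=\E(f-1)=0$. So only graphs in which the vertices $3,\dots,r$ are not isolated contribute.

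Fix such a graph. Expanding the $K_{ii'}$ means averaging over all labellings of the edges by elements of $\mathcal J$, and summing over $2^{|G|}$ choices of cosine or sine. We also multiply the first two factors by one term of (\ref{kernel}) for $Q=R$. The frequency of this term in $\rho_{n+1}$ is $\pm\lambda$, and we record it as an additional edge $\{1,2\}$ labelled $n+1$. Now no vertex is isolated. Each resulting term has the form $\la h_1,\dots,h_r\ra$ with $\|h_i\|_\infty\le1$, so it is at most $1$ in absolute value. The proportion of labellings with a repeated label is at most $|G|^2/M\le4^{|G|}/M$.

Suppose that the labels are distinct. For an edge labelled $l$, only the two functions at its ends depend on $\rho_l$, and each satisfies $|x_lT_lh_i|\le4/\lambda$ by (\ref{osc}). Choose a rooted spanning tree in every component. There are at least $r/2$ vertices which are not roots. List them with children before parents, and assign to each the label of the edge to its parent. The corresponding functions are triangular with respect to these labels. By Proposition \ref{bounds}(a), the term is at most $(C/\lambda)^{r/2}$ in absolute value. Together with (\ref{weights}), this proves (\ref{mj}).

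If $5\le r\le(\log\lambda)/(100d)$, then $e^{5dr^2}\le\lambda^{r/20}$ and $1/M\le\lambda^{-r/2}$. So (\ref{mj}) gives
$$|m_j|\le C^r\lambda^{-9r/20}\le C^r\lambda^{-9/4}.$$
These terms contribute $O(\lambda^{-9/4})$ to the sum. For larger $r$ we use $|m_j|\le2^{dr}$. Because of the factorials, their contribution decays faster than any power of $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maink}]
Assume (H). For $0\le\tau\le1$ put
$$F(\tau)=\sum_{j\ge0}\frac{(-\tau)^j}{j!}m_j=e\,\E\la fR,fR\mid1-\tau+\tau f\ra.$$
If $\tau\ge1/3$, then $f/3\le1-\tau+\tau f$. Lemma \ref{riesz}, applied for each fixed $f$, gives $|F(\tau)|\le C\lambda^{-2}$. By Lemma \ref{graphs}, $F$ differs from a quadratic polynomial by $o(\lambda^{-2})$ on $[0,1]$. Therefore
$$m_0=F(0)=3F(1/3)-3F(2/3)+F(1)+o(\lambda^{-2}),$$
and so
\begin{equation}\label{final}
\limsup_{\lambda\to\infty}\lambda^2m_0\le C,
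\end{equation}
where $C$ does not depend on $d$.

On the other hand, by (\ref{R}) and (\ref{f}), the function $h=fR$ satisfies
$$\E\|h\|_\gamma^2=\frac{\nu^d}2,\qquad\E\big(\|h\|_\gamma^2+\|\nabla h\|_\gamma^2\big)\le\frac{(d+3)\nu^d\lambda^2}2.$$
Proposition \ref{low} and the Cauchy--Schwarz inequality give
$$\lambda^2m_0=\lambda^2\,\E\la h,h\ra\ge\frac{\nu^d}{16(d+3)}.$$
For large $d$ this contradicts (\ref{final}).

Thus (H) is false. For some $k_0$ there is a decomposition of $\sigma=x_1\wedge\dots\wedge x_{k_0}$ with $\sum A(\sigma_j)=\delta A(\sigma)$, where $0<\delta<1$. It involves finitely many functions, so it takes place in a finite-dimensional subspace $X$ of $C(S_{k_0})$.

Given $k\ge k_0$, write $k=pk_0+r$ with $0\le r<k_0$. Take the $\ell_\infty$-sum of $p$ copies of $X$ and $r$ copies of $\F$. Its unit ball is a product, so $A$ is multiplicative on wedge products of simple vectors from different summands. Form the wedge product of $p$ copies of $\sigma$ and $r$ unit vectors, and expand each copy of $\sigma$. The result is a decomposition with ratio $\delta^p\le\delta^{k/(2k_0)}$.
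\end{proof}

\end{document}
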